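# Multiple correlation sequences: a sharp non-commutative structure theorem and a counterexample to Frantzikinakis' conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shalom characterized the 2-fold correlation sequences of two non-commuting actions of an abelian group, when two of the three functions are allowed to be unbounded. We prove a characterization for bounded functions, any number of actions and arbitrary countable groups. The loss in norm is at most Grothendieck's constant, and this is optimal. Shalom's theorem is a non-commutative version of a conjecture of Frantzikinakis, that every multiple correlation sequence of commuting transformations is an approximate integral combination of generalized nilsequences. We disprove that conjecture. It fails for $\mu(A\cap T^{-n}A\cap T^{-2n}A)$ in an ergodic system, even if nilsequences of every step are allowed.

## 1. Introduction

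### 1.1. Previous results

Let $\Gamma$ be a countable abelian group with dual $\Sigma$, and put $\xi_\gamma(\chi)=\chi(\gamma)$. Shalom [11, Theorem 1.7] considered the sequences
$$b(\gamma,\gamma')=\int T_\gamma S_{\gamma'}f\cdot T_\gamma g\cdot h\,d\mu,\qquad f,h\in L^2,\quad g\in L^\infty,$$
where the measure-preserving actions $T,S$ need not commute. He proved that they are exactly the sequences
$$\int_\Sigma G(\xi_\gamma)\,\xi_{\gamma'}\,d\sigma_2$$
given by a *spectral triple*: finite measures $\sigma_1,\sigma_2$ and a bounded operator $G:L^2(\sigma_1)\to L^2(\sigma_2)$. The functions $f,h$ that he constructs are Gaussian. His theorem therefore does not characterize the correlations of bounded functions, which form the class in [11, Definition 1.2].

For commuting transformations, Frantzikinakis [4, Problem 1] asked whether every multiple correlation sequence is a uniform limit of integral combinations of generalized nilsequences. This is Conjecture 1.5 of [11]. The following is known.

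- There are decompositions into a nilsequence and an error that is small on average. These are due to Bergelson, Host and Kra [2] for one transformation, Leng [7] for commuting transformations, and Andreevski and Hernández [1] for polynomial iterates of nilpotent actions.
- Briët and Green [3] showed that integral combinations of *continuous* nilsequences do not suffice. Their Appendix A explains why their construction does not handle generalized nilsequences.
- Shalom [13] proved the conjecture for ergodic nilsystems. The general case is recorded as open in [12] and in [13, Question 1.7].

### 1.2. The structure theorem

Let $k\ge1$ and let $\Gamma_1,\dots,\Gamma_k$ be countable groups. For a measure-preserving action $T$ write $T_\gamma f=f\circ T_\gamma^{-1}$. Given actions $T^i$ of $\Gamma_i$ on one probability space, with no commutation assumed, consider
$$b(\gamma_1,\dots,\gamma_k)=\int f_0\cdot T^1_{\gamma_1}\Big(f_1\cdot T^2_{\gamma_2}\big(f_2\cdots T^k_{\gamma_k}f_k\big)\Big)\,d\mu. \tag{1}$$
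For $k=2$ this is Shalom's expression. Let $\|b\|_{\rm cor}$ be the infimum of $\prod_{i=0}^k\|f_i\|_\infty$ over all representations (1).

A *spectral representation* of $b$ is a formula
$$b(\gamma_1,\dots,\gamma_k)=\langle\pi_1(\gamma_1)A_1\pi_2(\gamma_2)\cdots A_{k-1}\pi_k(\gamma_k)\xi,\eta\rangle. \tag{2}$$
Here $\pi_i$ is a unitary representation of $\Gamma_i$ on $H_i$, the operators $A_i:H_{i+1}\to H_i$ are bounded, $\xi\in H_k$ and $\eta\in H_1$. Let $\|b\|_{\rm sp}$ be the infimum of $\|\xi\|\|\eta\|\prod\|A_i\|$. Functions of the form (2) are known in harmonic analysis as Fourier transforms of completely bounded multilinear forms [14].

The complex Grothendieck constant $K_G<1.41$ (see [10]) is the least constant such that
$$\Big|\sum_{s,t} a_{st}\langle u_s,v_t\rangle\Big|\le K_G\max_{|x_s|=|y_t|=1}\Big|\sum_{s,t} a_{st}x_sy_t\Big| \tag{3}$$
for all finite complex matrices $(a_{st})$ and all unit vectors $u_s,v_t$.

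**Theorem A.** *For $b:\Gamma_1\times\dots\times\Gamma_k\to\mathbb C$ the following are equivalent.*

*(i) $b$ has the form (1) with all $f_i\in L^\infty$.*

*(ii) $b$ has the form (1) with $f_0,f_k\in L^2$ and the other $f_i\in L^\infty$.*

*(iii) $b$ has a spectral representation.*

*In (i) one may take $f_1=\dots=f_{k-1}=1$ and $|f_0|,|f_k|$ constant. Moreover,*
$$\|b\|_{\rm sp}\le\|b\|_{\rm cor}\le K_G\|b\|_{\rm sp}.$$
*The constant $K_G$ is optimal for each $k\ge3$ when all $\Gamma_i=\mathbb Z$, and for each $k\geq1$ when all $\Gamma_i$ are free of rank two.*

Suppose $k=2$ and the groups are abelian. Compress (2) to the cyclic subspaces of $\eta$ and $\xi$ and apply the spectral theorem. This gives $b=\int\xi_\gamma A_1(\xi_{\gamma'})\,d\sigma_1$, which is a spectral triple with $G$ the transpose of $A_1$. So Theorem A contains Shalom's equivalence, and it shows that every spectral triple is realized by bounded functions. For $k\ge 3$ the theorem concerns the nested expression (1), and we make no claim about $\int f_0\prod_i T^i_{\gamma_i}f_i\,d\mu$.

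### 1.3. The counterexample

Let $r\in\{1,2\}$. A *basic generalized nilsequence* on $\mathbb N^r$ is a sequence
$$\psi(n)=F(a_1^{n_1}\cdots a_r^{n_r}y).$$
Here $Y$ is a nilmanifold of any step and $y\in Y$. The $a_q$ are commuting translations whose joint action is ergodic for the Haar measure $m_Y$. The function $F$ is bounded and its set of discontinuities is $m_Y$-null.

Let $\mathcal N_r$ be the closed linear span of these sequences in $\ell^\infty(\mathbb N^r)$. Let $\mathcal I_r$ be the closed linear span of all sequences
$$n\mapsto\int\psi_s(n)\,d\nu(s),\qquad \psi_s\in\mathcal N_r,\qquad \int\|\psi_s\|_\infty\,d|\nu|(s)<\infty,$$
where $\nu$ is a complex measure and each map $s\mapsto\psi_s(n)$ is measurable.

This is at least as permissive as the definition in [13], which fixes the step and requires the $\psi_s$ to be uniformly bounded. Some bound is needed for the conjecture to have content, since every sequence $a$ equals $\sum_s2^{-s}\psi_s$ with $\psi_s=2^sa(s)1_{\{s\}}$.

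**Theorem B.** *There are an ergodic invertible system $(X,\mu,T)$, a measurable function $f$ with $f^3=1$, and a set $A$ of measure $1/3$, such that the sequences*
$$c_2(m,n)=\int f\cdot(f\circ T^m)\cdot(f\circ T^n)\,d\mu,\qquad c_1(n)=c_2(n,2n),$$
$$a(n)=\mu(A\cap T^{-n}A\cap T^{-2n}A)$$
*satisfy, in the supremum norm,*
$$\operatorname{dist}(c_1,\mathcal I_1)=1,\qquad \operatorname{dist}(c_2,\mathcal I_2)=1,\qquad \operatorname{dist}(a,\mathcal I_1)\ge\tfrac1{27}.$$

Since $|c_r|\le1$, no integral combination approximates $c_r$ better than the zero sequence does. The statement about $c_1$ disproves the one-variable conjecture of [11, 12, 13] for every order $\ell\ge2$, by taking the remaining functions to be $1$. The statement about $c_2$ disproves the version in several variables.

### 1.4. Methods and credit

For Theorem A we use Halmos dilations, as in [11]. We replace the Gaussian process of [11] by a bounded, unitarily invariant process. Rotation-invariant rounding with the optimal constant appears, in the real case, in work of Naor and Regev [9].

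For Theorem B we take three ideas from [3]: an identity modulo $3$, an infinite product with rare carries, and test functionals combined with dominated convergence. The test set in [3] is mapped into a closed null set by an irrational rotation, so Riemann integrable functions can take arbitrary values on it. Our functionals are instead spread over Bohr sets of growing rank. The main new step is that their limit distributions on *every* ergodic nilsystem are absolutely continuous (Proposition 4).

## 2. Proof of Theorem A

**Lemma 1.** *Let $D$ be a countable set of unit vectors in a complex Hilbert space. Let $X=(S^1)^D\times(S^1)^D$, with coordinate functions $x_u,y_u$ for $u\in D$. There is a Borel probability measure $\mu$ on $X$ such that*
$$\langle u,v\rangle=K_G\int x_u\overline{y_v}\,d\mu\qquad(u,v\in D),$$
*and $\mu$ is invariant under the permutation of coordinates induced by any unitary $U$ with $UD=D$.*

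*Proof.* Write $D$ as an increasing union of sets $D_n$ with $|D_n|\le n$. Fix linear isometries $I_n:\operatorname{span}D_n\to\mathbb C^n$. Let $N_n$ be a finite $1/n$-net in the unit sphere of $\mathbb C^n$. Let $q_n$ be a Borel map from the sphere to $N_n$ that moves points by at most $1/n$.

By (3) and the separation theorem, the matrix $(K_G^{-1}\langle s,t\rangle)_{s,t\in N_n}$ lies in the convex hull of the matrices $(\alpha_s\overline{\alpha'_t})$ with $|\alpha_s|=|\alpha'_t|=1$. So there are unimodular random variables $\alpha_s,\alpha_t'$ with
$$K_G\,\mathbb E\,\alpha_s\overline{\alpha'_t}=\langle s,t\rangle.$$
Let $R$ be an independent Haar-random unitary of $\mathbb C^n$. Put
$$x_u=\alpha_{q_n(RI_nu)},\qquad y_u=\alpha'_{q_n(RI_nu)}\qquad(u\in D_n),$$
and set the other coordinates equal to $1$. Call the resulting law $\mu_n$. Then
$$\Big|K_G\int x_u\overline{y_v}\,d\mu_n-\langle u,v\rangle\Big|\le 2/n\qquad(u,v\in D_n).$$

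If two tuples in $D_n$ have the same Gram matrix, their images under $I_n$ differ by a unitary of $\mathbb C^n$. By invariance of Haar measure, the corresponding tuples of pairs $(x_u,y_u)$ have the same law under $\mu_n$. For large $n$ this applies to any fixed tuple in $D$ and its image under $U$. Hence any weak limit point of $(\mu_n)$ has both properties. ∎

**The easy implications.** Clearly (i) implies (ii). Given (ii), let $\pi_i$ be the Koopman representation of $T^i$, let $A_i$ be multiplication by $f_i$, and take $\xi=f_k$, $\eta=\overline{f_0}$. This gives (iii) and $\|b\|_{\rm sp}\le\|b\|_{\rm cor}$.

**(iii) implies (i).** We may assume $b\neq0$ and, by scaling, that $\xi,\eta$ and all $A_i$ have norm $1$. Put $H=\bigoplus H_i$. Extend each $\pi_i$ to $H$ by the identity and each $A_i$ by zero. Formula (2) remains true.

Let $\mathcal K=H\oplus H^{(1)}\oplus\dots\oplus H^{(k-1)}$, where each $H^{(i)}$ is a copy of $H$. Extend the $\pi_i$ to $\mathcal K$ by the identity. Let $U_i$ act on $H\oplus H^{(i)}$ as the Halmos unitary [5]
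$$\begin{pmatrix}A_i&(I-A_iA_i^*)^{1/2}\\(I-A_i^*A_i)^{1/2}&-A_i^*\end{pmatrix},$$
and as the identity on the other summands.

Compute $\pi_1(\gamma_1)U_1\cdots U_{k-1}\pi_k(\gamma_k)\xi$ from right to left. The vector to which $U_i$ is applied has zero $H^{(i)}$-component, so $U_i$ acts on its $H$-component as $A_i$. Since $\eta\in H$, formula (2) holds with $U_i$ in place of $A_i$.

Put $R_0=I$, $R_i=U_1\cdots U_i$, $\rho_i=R_{i-1}\pi_iR_{i-1}^{-1}$ and $\xi'=R_{k-1}\xi$. Then
$$b(\gamma_1,\dots,\gamma_k)=\langle\rho_1(\gamma_1)\cdots\rho_k(\gamma_k)\xi',\eta\rangle.$$
Let $D$ be the orbit of $\{\xi',\eta\}$ under the countable group generated by all $\rho_i(\gamma)$, and apply Lemma 1. Permuting coordinates defines measure-preserving actions $T^i$ with $T^i_\gamma x_u=x_{\rho_i(\gamma)u}$. Therefore
$$b(\gamma_1,\dots,\gamma_k)=K_G\int\overline{y_\eta}\cdot T^1_{\gamma_1}\cdots T^k_{\gamma_k}x_{\xi'}\,d\mu.$$
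This proves (i) in the stated form, and the bound $\|b\|_{\rm cor}\le K_G\|b\|_{\rm sp}$.

**Optimality.** Let $w_1,\dots,w_m$ be unit vectors in a finite-dimensional space $H$. Choose unitaries $B_s$, $s\in\mathbb Z$, with $B_sw_1=w_s$ for $1\le s\le m$. On $\ell^2(\mathbb Z)\otimes H$ define
$$P(e_s\otimes w)=e_{s+1}\otimes w,\qquad B(e_s\otimes w)=e_s\otimes B_sw,\qquad \xi=e_0\otimes w_1.$$
Then $P^{-s}BP^s\xi=e_0\otimes w_s$ for $1\le s\le m$. So the function
$$b(n_1,n_2,n_3)=\langle P^{n_1}B^*P^{n_2}BP^{n_3}\xi,\xi\rangle$$
has $\|b\|_{\rm sp}\le1$ and $b(-s,s-t,t)=\langle w_t,w_s\rangle$. Any representation (1) of $b$ gives
$$\langle w_t,w_s\rangle=\int T^2_{-s}(f_1\cdot T^1_sf_0)\cdot T^2_{-t}(f_2\cdot T^3_tf_3)\,d\mu.$$
The first factor depends only on $s$ and the second only on $t$. Thus (3) holds for vectors chosen among the $w_s$, with constant $\prod\|f_i\|_\infty$. The $w_s$ were arbitrary, so a general bound $\|b\|_{\rm cor}\le K\|b\|_{\rm sp}$ forces $K\ge K_G$.

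For the free group on $x,y$ and $k=1$, put $\pi(x)=P$, $\pi(y)=B$ and $b(\gamma)=\langle\pi(\gamma)\xi,\xi\rangle$. With $g_s=x^{-s}yx^s$, any representation (1) gives
$$\langle w_t,w_s\rangle=b(g_s^{-1}g_t)=\int T_{g_s}f_0\cdot T_{g_t}f_1\,d\mu,$$
and the same conclusion follows.

For larger $k$, let $b$ be independent of the extra variables. Setting them equal to the identity in (1) reduces to the cases above. ∎

## 3. The system for Theorem B

Write $\mathbb T=\mathbb R/\mathbb Z$, and let $\|t\|$ be the distance from $t$ to $0$. Let $\omega$ be a primitive cube root of unity and $h=1_{[0,1/3)}$. Define
$$C_2(s,t)=\int_{\mathbb T}\omega^{h(x)+h(x+s)+h(x+t)}\,dx,\qquad C_1(t)=C_2(t,2t).$$
Translation by $\delta$ changes $h$ on a set of measure at most $2|\delta|$. So $|C_r|\le1$, and $C_r$ is $12$-Lipschitz for the maximum metric on $\mathbb T^r$.

Put $\theta_1=1/3$ and $\theta_2=(1/3,2/3)$. Since $h(x)+h(x+1/3)+h(x+2/3)=1$, we have
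$$C_r(0)=1,\qquad C_r(\theta_r)=C_r(-\theta_r)=\omega. \tag{4}$$

Let $\beta=(\beta_l)_{l\ge1}$ satisfy $0<\beta_l\le2^{-l}$, with $1,\beta_1,\beta_2,\dots$ linearly independent over $\mathbb Q$. We choose $\beta$ in Section 5. On $X=\mathbb T^{\mathbb N}\times\mathbb Z/3\mathbb Z$, with Haar measure $\mu$, set
$$T(x,z)=\Big(x+\beta,\ z+\sum_{l\ge1}\big(h(x_l+\beta_l)-h(x_l)\big)\Big).$$
By Borel–Cantelli, almost surely only finitely many terms of the sum are nonzero. So $T$ is an invertible measure-preserving skew product. Let $f(x,z)=\omega^z$ and $A=\{z=0\}$.

**Lemma 2.** *The system is ergodic, and*
$$c_r(n)=\prod_{l\ge1}C_r(\beta_ln)\quad(n\in\mathbb N^r),\qquad 27a-c_1-\overline{c_1}\in\mathcal I_1.$$

*Proof.* Almost everywhere,
$$f\circ T^n=f\cdot\prod_l\omega^{h(x_l+n\beta_l)-h(x_l)}.$$
The product formula follows from $f^3=1$, $\omega^{-2}=\omega$, the independence of the $x_l$, and bounded convergence. In the same way,
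$$\varphi(n):=\langle f\circ T^n,f\rangle=\prod_l\max(0,1-3\|n\beta_l\|).$$
By Weyl's theorem the upper Cesàro mean of $\varphi$ is at most $3^{-j}$ for every $j$, so it is $0$.

The functions $\chi(x)f^q$, where $\chi$ is a character of $\mathbb T^{\mathbb N}$ and $q\in\{0,\pm1\}$, form an orthonormal basis of $L^2(\mu)$. For $u=\chi f^{\pm1}$ we have $|\langle u\circ T^n,u\rangle|=\varphi(n)$. By the mean ergodic theorem, such $u$ are orthogonal to the invariant functions. So is each $\chi\ne1$, since it is an eigenfunction with eigenvalue $\chi(\beta)\ne1$. Hence $T$ is ergodic.

Finally, expand $1_A=(1+f+\bar f)/3$ and integrate first in $z$. This gives
$$27a(n)=1+4\varphi(n)+2\varphi(2n)+c_1(n)+\overline{c_1(n)}.$$
The first three terms lie in $\mathcal I_1$ by Herglotz's theorem. ∎

## 4. Weights and nilsystems

### 4.1. A countable family containing all nilsystems

We use three standard facts.

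**(N1)** [6, §1.11]. Given a nilmanifold $Y$ and finitely many translations of it, there are a connected, simply connected nilpotent Lie group $G$, a lattice $\Delta\le G$, and an embedding $Y\subset G/\Delta$ under which these translations are restrictions of translations by elements of $G$.

**(N2)** [8]. Such a pair $(G,\Delta)$ is determined up to isomorphism by the finitely presented group $\Delta$. Hence there are only countably many pairs.

**(N3)** [6, Section 2]. Let a finitely generated subgroup of a nilpotent Lie group act on a nilmanifold of that group. Each orbit closure is an orbit of a closed subgroup $E$. It carries exactly one invariant probability measure, and this measure is $E$-invariant.

The support of an ergodic measure is an orbit closure, so (N3) describes all ergodic measures. In particular, an action that is ergodic for Haar measure is uniquely ergodic.

For each pair $(G,\Delta)$ fix an increasing sequence of compact sets exhausting $G$. For each set $K$ in this sequence define a compact $\mathbb Z^r$-system $(Z,S)$ as follows.

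- For $r=1$, let $Z=K\times G/\Delta$.
- For $r=2$, let $Z$ consist of those $(a_1,a_2,y)\in K^2\times G/\Delta$ such that $w(a_1,a_2)y=y$ for every word $w$ in the commutator subgroup of the free group on two letters.

The generator $S_q$ fixes $a_1,\dots,a_r$ and sends $y$ to $a_qy$. For $r=2$ the set $Z$ is closed. It is invariant because the commutator subgroup is normal, and $S_1,S_2$ commute on it.

Call this countable family of systems $\mathcal Z_r$, and put $d(Z)=\dim G$. By (N1) and (N3), every basic generalized nilsequence has the form
$$\psi(n)=F(S^nz),\qquad z\in Y\subset Z\in\mathcal Z_r, \tag{5}$$
where $Y$ is closed and invariant, $Y$ has a unique invariant probability measure $m_Y$, and $F:Y\to\mathbb C$ is bounded and continuous $m_Y$-almost everywhere.

### 4.2. The weights

Fix $r\in\{1,2\}$ and $p\in\mathbb N$. The objects below depend on $(r,p)$, but we omit this from the notation. Put $\varepsilon_l=1/(10pl^2)$, and define a probability density on $\mathbb T^r$ by
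$$\tau_l(t)=\prod_{q=1}^r\varepsilon_l^{-1}\max(0,1-\|t_q\|/\varepsilon_l).$$
Set
$$\kappa_l(t)=\frac13\sum_{e\in\{0,\pm\theta_r\}}\tau_l(t-e),\qquad v_l(t)=\frac13\sum_{e\in\{0,\pm\theta_r\}}\overline{C_r(e)}\,\tau_l(t-e).$$
Then
$$\int\kappa_l=1,\qquad |v_l|\le\kappa_l\le\varepsilon_l^{-r},\qquad \|v_l\|_2^2\le\varepsilon_l^{-r},\qquad \|\widehat{v_l}\|_\infty\le3^{-1/2}. \tag{6}$$
The last bound holds because $|1+\bar\omega(\zeta+\bar\zeta)|=\sqrt3$ for each cube root of unity $\zeta$. By (4) and the Lipschitz bound,
$$\Big|\int v_lC_r-1\Big|\le12\varepsilon_l,\qquad \Big|\int v_l\overline{C_r}\Big|\le3^{-1/2}+12\varepsilon_l. \tag{7}$$

On $\Omega_j=(\mathbb T^r)^j$, with points $t=(t_1,\dots,t_j)$, define for $0\le i\le j$
$$W_{i,j}(t)=\prod_{i<l\le j}\kappa_l(t_l),\qquad V_j(t)=\prod_{l\le j}v_l(t_l),\qquad B_i=\prod_{l\le i}\varepsilon_l^{-r}.$$
Empty products equal $1$. Thus
$$|V_j|\le W_{0,j}\le B_iW_{i,j},\qquad W_{i,j}\le B_j.$$

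For $n\in\mathbb Z^r$ write $\mathbf t_j(n)=(\beta_1n,\dots,\beta_jn)\in\Omega_j$. By linear independence, translation by $\mathbf t_j(n)$ is a uniquely ergodic action of $\mathbb Z^r$ on $\Omega_j$.

The next lemma shows that a nilmanifold of dimension $d$ can detect at most $d$ of the steps $W_{l-1,j}\to W_{l,j}$.

**Lemma 3.** *Let $Z\in\mathcal Z_r$ and $d=d(Z)$. Let $\lambda$ be a probability measure on $\Omega_j\times Z$ invariant under the maps $(t,z)\mapsto(t+\mathbf t_j(n),S^nz)$. Let $F\in C(Z)$ with $F\ge0$. Then, whenever $0=i_0<i_1<\dots<i_{d+1}\le j$,*
$$\int W_{0,j}F\,d\lambda\le\sum_{s=0}^dB_{i_s}\int W_{i_{s+1},j}F\,d\lambda. \tag{8}$$
*Also, for every $j$,*
$$\Big|\int V_jF\,d\lambda\Big|\le\big(3^{d-j}\varepsilon_j^{-rd}\big)^{1/2}\|F\|_\infty. \tag{9}$$

*Proof.* Both inequalities are preserved by averaging over $\lambda$, so we may assume that $\lambda$ is ergodic. The coordinates $a_1,\dots,a_r$ are then almost surely constant. So $\lambda$ is an ergodic measure for a finitely generated group of translations of the nilmanifold $\Omega_j\times G/\Delta$. By (N3), it is the $E$-invariant measure on a compact orbit of a closed subgroup $E\le\Omega_j\times G$.

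The marginal of $\lambda$ on $\Omega_j$ is Haar measure. Hence $E$ projects onto $\Omega_j$, and $\dim E\ge rj$. The kernel of the projection $E\to G$ is therefore a closed subgroup of $\Omega_j$ of codimension at most $d$, and it preserves $\lambda$.

Let $\Lambda\subset(\mathbb Z^r)^j$ be the annihilator of this kernel. It has rank at most $d$. Writing $\chi_k$ for the character of $\Omega_j$ with frequency $k$, invariance under the kernel gives
$$\int\chi_k(t)F(z)\,d\lambda=0\qquad(k\notin\Lambda). \tag{10}$$

Write $k=(k_1,\dots,k_j)$ with blocks $k_l\in\mathbb Z^r$. Let $J$ be the set of indices that occur as the position of the first nonzero block of some $k\in\Lambda\setminus\{0\}$. Vectors with distinct first positions are linearly independent, so $|J|\le d$.

*Proof of (8).* One of the $d+1$ intervals $(i_s,i_{s+1}]$ misses $J$. Fix this $s$, and let $k\in\Lambda$. There are two cases.

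- If $k_l\ne0$ for some $l\le i_s$, the Fourier coefficients of $W_{i_s,j}$ and $W_{i_{s+1},j}$ at $k$ both vanish.
- Otherwise $k_l=0$ for all $l\le i_{s+1}$. The two coefficients then agree, because $\int\kappa_l=1$.

By (10) and Fejér's theorem,
$$\int W_{i_s,j}F\,d\lambda=\int W_{i_{s+1},j}F\,d\lambda.$$
Since $W_{0,j}\le B_{i_s}W_{i_s,j}$, the left side of (8) is at most the $s$-th term on the right. The other terms are nonnegative.

*Proof of (9).* By (10), we may replace $V_j$ by its orthogonal projection $V_j^\Lambda$ onto the closed span of $\{\chi_k:k\in\Lambda\}$ in $L^2(\Omega_j)$. The homomorphism $k\mapsto(k_l)_{l\in J}$ is injective on $\Lambda$, by the definition of $J$. So (6) gives
$$\|V_j^\Lambda\|_2^2=\sum_{k\in\Lambda}\prod_{l\le j}|\widehat{v_l}(k_l)|^2\le3^{|J|-j}\prod_{l\in J}\|v_l\|_2^2\le3^{d-j}\varepsilon_j^{-rd}.$$
Now apply the Cauchy–Schwarz inequality. ∎

## 5. Proof of Theorem B

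### 5.1. Choosing the frequencies

For each $Z\in\mathcal Z_1\cup\mathcal Z_2$, fix a countable dense subset of the nonnegative functions in $C(Z)$. Enumerate all quadruples $(r,p,Z,F)$ with $r\in\{1,2\}$, $p\in\mathbb N$, $Z\in\mathcal Z_r$ and $F$ in the chosen subset.

We choose $\beta_1,M_1,\beta_2,M_2,\dots$ in this order, starting from $M_0=1$. At stage $j$, first choose
$$0<\beta_j\le2^{-j}/M_{j-1}$$
outside the rational span of $1,\beta_1,\dots,\beta_{j-1}$.

Next choose an integer $M_j>M_{j-1}$. Write $\mathbb E_j$ for the average over $n\in\{1,\dots,M_j\}^r$. For $z\in Z$, define a measure on $Z$ and a functional on $\ell^\infty(\mathbb N^r)$ by
$$\rho^z_{i,j}=\mathbb E_j\,W_{i,j}(\mathbf t_j(n))\,\delta_{S^nz},\qquad L_j(\psi)=\mathbb E_j\,V_j(\mathbf t_j(n))\,\psi(n).$$
We take $M_j$ so large that the following hold for each of the first $j$ quadruples, with $d=d(Z)$.

**(a)** For all $z\in Z$ and all $0=i_0<\dots<i_{d+1}\le j$,
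$$\rho^z_{0,j}(F)\le\sum_{s=0}^dB_{i_s}\rho^z_{i_{s+1},j}(F)+1/j.$$

**(b)** For all $z\in Z$,
$$\big|L_j\big(n\mapsto F(S^nz)\big)\big|\le\big(3^{d-j}\varepsilon_j^{-rd}\big)^{1/2}\|F\|_\infty+1/j.$$

**(c)** We have $|\mathbb E_j\Phi(\mathbf t_j(n))-\int\Phi|\le1/j$ whenever $\Phi(t)$ is one of
$$W_{i,j}(t),\qquad |W_{i,j}(t+\mathbf t_j(e_q))-W_{i,j}(t)|,$$
$$V_j(t)\prod_{l\le j}C_r(t_l),\qquad V_j(t)\prod_{l\le j}\overline{C_r(t_l)}.$$
Here $0\le i\le j$, and $e_1,\dots,e_r$ is the standard basis of $\mathbb Z^r$.

**(d)** $B_j/M_j\le1/j$.

There are finitely many conditions, and each holds for all sufficiently large $M_j$. For (d) this is clear, and for (c) it is Weyl's theorem.

For (a) and (b), suppose that one of the inequalities failed for arbitrarily large side lengths $M$, at points $z_M\in Z$. Consider the empirical measures of $(\mathbf t_j(n),S^nz_M)$ for $n\in\{1,\dots,M\}^r$. Since $\Omega_j\times Z$ is compact, they have a weak limit point, and it is invariant. This limit would violate (8) or (9) by at least $1/j$, a contradiction. Note that Lemma 3 involves only $\beta_1,\dots,\beta_j$, which are already chosen.

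This defines $\beta$, and hence the system of Section 3. From now on fix $r$ and $p$. By (c) and $|V_j|\le W_{0,j}$,
$$\limsup_{j\to\infty}\|L_j\|\le1. \tag{11}$$
Since $\varepsilon_j^{-1}$ grows polynomially, the right side of (b) tends to $0$. By linearity, density and (11),
$$L_j\big(n\mapsto F(S^nz)\big)\to0\qquad\text{for all }Z\in\mathcal Z_r,\ z\in Z,\ F\in C(Z). \tag{12}$$

### 5.2. Absolute continuity

**Proposition 4.** *Let $Z\in\mathcal Z_r$. Let $Y\subset Z$ be a closed invariant set with a unique invariant probability measure $m_Y$, and let $z\in Y$. Then every weak limit point of $(\rho^z_{0,j})_j$ is absolutely continuous with respect to $m_Y$.*

*Proof.* Let $\rho_0$ be a limit point. By a diagonal argument, pass to a further subsequence along which $\rho^z_{i,j}\to\rho_i$ for every $i\geq 0$. By (c), each $\rho_i$ is a probability measure on $Y$.

We first show that $\rho_i\to m_Y$ weakly as $i\to\infty$. Translating one coordinate by $\beta_l$ changes $\kappa_l$ by at most $2\beta_l/\varepsilon_l$ in $L^1$. Telescoping gives
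$$\int|W_{i,j}(t+\mathbf t_j(e_q))-W_{i,j}(t)|\,dt\le\alpha_i:=\sum_{l>i}2^{1-l}/\varepsilon_l,$$
and $\alpha_i\to0$.

Let $F\in C(Y)$ with $\|F\|_\infty\le1$. In the average defining $\rho^z_{i,j}(F\circ S_q)$, replace $W_{i,j}(\mathbf t_j(n))$ by $W_{i,j}(\mathbf t_j(n+e_q))$. For large $j$ this costs at most $\alpha_i+1/j$, by (c). The new average differs from $\rho^z_{i,j}(F)$ by boundary terms of total size at most $2B_j/M_j\le 2/j$. Hence
$$|\rho_i(F\circ S_q)-\rho_i(F)|\le\alpha_i.$$
Every weak limit point of $(\rho_i)$ is therefore invariant, and so equals $m_Y$.

Next, (a) and density give an inequality of measures:
$$\rho_0\le\sum_{s=0}^dB_{i_s}\rho_{i_{s+1}}\qquad\text{for all }0=i_0<i_1<\dots<i_{d+1}. \tag{13}$$

Let $N\subset Y$ be closed with $m_Y(N)=0$. By the portmanteau theorem, $\rho_i(N)\to0$. Given $\epsilon>0$, choose $i_1<i_2<\dots<i_{d+1}$ successively so that
$$\rho_{i_{s+1}}(N)\le\epsilon/B_{i_s}\qquad(0\le s\le d).$$
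Then (13) gives $\rho_0(N)\le(d+1)\epsilon$. So $\rho_0$ vanishes on all closed $m_Y$-null sets. By inner regularity it vanishes on all $m_Y$-null Borel sets. ∎

### 5.3. The functionals vanish on integral combinations

**Proposition 5.** *For every $u\in\mathcal I_r$ we have $L_j(u)\to0$.*

*Proof.* First let $\psi(n)=F(S^nz)$ be as in (5). Every subsequence of $(\rho^z_{0,j})$ has a weakly convergent subsequence. So it suffices to show that $L_j(\psi)\to0$ along any subsequence on which $\rho^z_{0,j}$ converges, say to $\rho_0$.

By Proposition 4, $F$ is continuous $\rho_0$-almost everywhere. In particular, it is measurable for the completion of $\rho_0$. Given $\epsilon>0$, choose $F'\in C(Z)$ with $\int_Y|F-F'|\,d\rho_0<\epsilon$. Since $|V_j|\le W_{0,j}$,
$$|L_j(\psi)|\le\big|L_j\big(n\mapsto F'(S^nz)\big)\big|+\int_Y|F-F'|\,d\rho^z_{0,j}.$$
The first term tends to $0$ by (12). The function $|F-F'|$ is bounded and $\rho_0$-almost everywhere continuous on $Y$, so the second term tends to $\int_Y|F-F'|\,d\rho_0<\epsilon$. Thus $L_j(\psi)\to0$.

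By (11), the sequences $u$ with $L_j(u)\to0$ form a closed subspace of $\ell^\infty(\mathbb N^r)$. It therefore contains $\mathcal N_r$. Each $L_j$ is a finite sum, so
$$L_j\Big(\int\psi_s\,d\nu(s)\Big)=\int L_j(\psi_s)\,d\nu(s).$$
This tends to $0$ by dominated convergence. Hence the subspace contains $\mathcal I_r$. ∎

### 5.4. Conclusion

For $l>j$ and $n\in\{1,\dots,M_j\}^r$, every coordinate of $\beta_ln$ is at most $2^{-l}$. Lemma 2 and the Lipschitz bound give
$$\Big|c_r(n)-\prod_{l\le j}C_r(\beta_ln)\Big|\le12\cdot2^{-j}.$$
Together with (c) and (11), this yields
$$L_j(c_r)=\prod_{l\le j}\int v_lC_r+o(1),\qquad L_j(\overline{c_r})=\prod_{l\le j}\int v_l\overline{C_r}+o(1).$$
All the factors have modulus at most $1$, and $12\sum_l\varepsilon_l<2/p$. So (7) implies
$$\liminf_j|L_j(c_r)|\ge1-2/p,\qquad L_j(\overline{c_r})\to0. \tag{14}$$

Let $u\in\mathcal I_r$. By (11), (14) and Proposition 5,
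$$\|c_r-u\|_\infty\ge\limsup_j|L_j(c_r-u)|\ge1-2/p.$$
The system does not depend on $p$, so we may let $p\to\infty$. Since $|c_r|\le1$, we obtain $\operatorname{dist}(c_r,\mathcal I_r)=1$ for $r=1,2$.

Finally take $r=1$. Lemma 2, Proposition 5 and (14) give $27L_j(a)=L_j(c_1)+o(1)$. The same argument then shows that $\operatorname{dist}(a,\mathcal I_1)\ge1/27$. ∎
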